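\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\vin}{v^{\textup{in}}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{The three-dimensional Euler equations with arbitrary $C^\beta$ initial data, $\beta<1/3$: no loss of regularity and sharp control of the energy}
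\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $0<\beta<1/3$ and $\gamma=2\beta/(1-\beta)$. We show that every divergence-free datum in $C^\beta(\T^3)$ has infinitely many global weak Euler solutions in $C^\beta_{x,t}$, with the same exponent. Their energy can be prescribed at all times $t\ge0$. A bounded non-decreasing function $h$ with $h(0)=0$ is the energy gain of such a solution for every datum if and only if $h\in C^\gamma$ and $\liminf_{t\to0}h(t)/t^\gamma>0$. For $1/3<\beta<1$, some $C^\beta$ data have no $C^\beta$ solution.
\end{abstract}

\section{Introduction}
We consider the initial value problem for an ideal incompressible fluid on $\T^3=(\R/2\pi\mathbb Z)^3$,
\begin{equation}\label{e:euler}
\partial_tv+\div(v\otimes v)+\nabla p=0,\qquad \div v=0,\qquad v|_{t=0}=\vin,
\end{equation}
with a datum in the H\"older space $C^\beta$, $0<\beta<1$. Data and velocities are always divergence-free. By Galilean invariance we also take them to have zero mean. Throughout,
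\[ \gamma=\frac{2\beta}{1-\beta}. \]
The following results describe the energy $\|v(t)\|_{L^2}^2$ of weak solutions $v\in C^\beta_{x,t}$.

\begin{thm}\label{t:known}\leavevmode
\begin{enumerate}
\item \cite{CET} If $\beta>1/3$, the energy is constant.
\item \cite{Is13} If $\beta\le1/3$, the energy is a $C^\gamma$ function of time.
\item \cite{Is18,BDSV} If $\beta<1/3$, every smooth positive function on $[0,T]$ is the energy of some solution.
\end{enumerate}
\end{thm}

The third statement rests on the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS09,DLS13}. De Rosa and Tione \cite{DT} extended it to positive profiles in $C^{\gamma'}$ for any $\gamma'>\gamma$, and Isett and Oh \cite{IO} treated non-negative profiles for $\beta<1/5$. In these works the initial datum is produced by the construction.

Less is known when the datum is given. Every $L^2$ datum has weak solutions \cite{W}, and by a recent theorem of Demmel and Wiedemann \cite{DW} it has one whose energy never exceeds its initial value. Cheskidov, Zeng and Zhang \cite{CZZ} found dissipative solutions for a class of rough data. These constructions give no H\"older bounds. H\"older solutions are non-unique for an $L^2$-dense set of data \cite{DS,DRS}, even among admissible solutions, and for all smooth data \cite{DH}. The closest result to ours is that of Khor, Miao and Ye \cite{KMY}. For $\beta<\bar\beta<1/3$, they construct infinitely many $C^\beta$ solutions from any $C^{\bar\beta}$ datum. The energy is prescribed for $t\ge1$, within a band that lies far above its initial value. They ask how far the energy can be controlled, and whether it can be dissipated.

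Our main result removes the loss of regularity and prescribes the energy from the initial time.

\begin{thm}\label{t:main}
Let $0<\beta<1/3$ and $\vin\in C^\beta(\T^3)$. Let $e\in C^\gamma([0,\infty))$ satisfy $e(0)=\|\vin\|_{L^2}^2$ and, for some $c>0$,
\begin{equation}\label{e:lower}
e(t)\ge e(0)+c\min(t^\gamma,1)\qquad\text{for all }t\ge0.
\end{equation}
Then \eqref{e:euler} has uncountably many weak solutions $v\in C^\beta(\T^3\times[0,\infty))$ with $\|v(t)\|_{L^2}^2=e(t)$ for all $t\ge0$.
\end{thm}

The constant $c$ may be arbitrarily small. If the initial gain is large enough, then nothing is required at later times.

\begin{thm}\label{t:free}
Given $0<\beta<1/3$, $\vin\in C^\beta$ and $t_*>0$, there is $C_*$ such that Theorem \ref{t:main} holds with \eqref{e:lower} replaced by
\[ e(t)\ge e(0)+C_*t^\gamma\ \text{ for }t\le t_*,\qquad e(t)\ge0\ \text{ for }t\ge t_*. \]
\end{thm}

The rate $t^\gamma$ cannot be lowered by any factor tending to zero, even along a sequence of times.

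\begin{thm}\label{t:sharp}
Let $0<\beta<1$, and let $h\ge0$ be non-decreasing with $\liminf_{t\to0}h(t)/t^\gamma=0$. There is $\vin\in C^\beta(\T^3)$ such that, for any $T>0$, every weak solution on $[0,T]$ with $\|v(t)\|_{L^2}^2\le\|\vin\|_{L^2}^2+h(t)$ is unbounded in $C^\beta(\T^3)$.
\end{thm}

For $h=0$ this phenomenon is not new. Bardos and Titi \cite{BT} found shear flows that leave $C^\beta$ instantly. Guo, Xiong and Zhao \cite{GXZ} constructed planar data whose unique admissible solution does so. Theorem \ref{t:sharp} adds the rate, which matches Theorem \ref{t:main}.

\begin{cor}\label{c:main}\leavevmode
\begin{enumerate}
\item Let $0<\beta<1/3$, and let $h$ be bounded and non-decreasing with $h(0)=0$. Every $\vin\in C^\beta$ has a global $C^\beta_{x,t}$ solution with energy $\|\vin\|_{L^2}^2+h(t)$ if and only if $h\in C^\gamma$ and $\liminf_{t\to0}h(t)/t^\gamma>0$.
\item If $0<\beta<1/3$, every $C^\beta$ datum has a global $C^\beta_{x,t}$ solution. If $1/3<\beta<1$, some $C^\beta$ datum has no $C^\beta_{x,t}$ solution on any time interval.
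\item If $0<\beta<1/3$ and $T>0$, any two $C^\beta$ data are the values at $t=0$ and $t=T$ of a $C^\beta_{x,t}$ solution.
\end{enumerate}
\end{cor}

We have not been able to decide the case $\beta=1/3$ of the second statement. Theorem \ref{t:main} at that exponent would contain the endpoint of Onsager's conjecture, and our iteration uses the inequality $3\beta<1$ to absorb its losses.

The proof of Theorem \ref{t:main} has two parts. The first is a convex integration step whose constants do not depend on the period of the torus. We can therefore repeat one and the same step after rescaling, with a fixed ratio between consecutive frequencies, and no regularity is lost. The step uses the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS} and the space-time cutoffs of \cite{BDSV}. It concentrates the stress in time by a finite Newton iteration, as in Giri and Radu \cite{GR} (see also \cite{CL}), and we carry this out on a transported stress potential, as in Isett \cite{Is18}.

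The second part is the construction of a starting flow that has scale-invariant pointwise bounds and almost no excess energy. We obtain it from an equation with a weak nonlinear damping, through a maximum principle for Poisson averages of the energy density. This is a variant of the uniformly local energy estimates of \cite{LR}. Damping above a time-dependent wavenumber was used in \cite{CZZ}. Absorbing the error of a time-dependent mollifier into a positive stress is an idea of \cite{DW}.

Section \ref{s:notation} sets up notation. Section \ref{s:outline} states three propositions and deduces Theorems \ref{t:main} and \ref{t:free} and Corollary \ref{c:main}. The iterative step is constructed in Section \ref{s:step}, and its stress and energy are estimated in Sections \ref{s:stress} and \ref{s:energy}. Section \ref{s:start} builds the starting flows, and Section \ref{s:sharp} proves Theorem \ref{t:sharp}. The appendices contain the linear estimates.

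\section{Notation}\label{s:notation}
For $L\in\mathbb N$ let $\T_L=(\R/2\pi L\mathbb Z)^3$. We view functions on $\T_L$ as periodic functions on $\R^3$. We write $\av f$ for the spatial mean, and $L^p$ norms refer to the normalised measure. The symbols $\|f\|_k$, $\|f\|_{k+\alpha}$ and $[f]_\beta$ denote the spatial $C^k$ norms, H\"older norms and H\"older seminorms. H\"older spaces on unbounded domains consist of bounded functions with finite seminorm. We put
\[ d_yf=f(\cdot+y)-f,\qquad a^{\otimes2}=a\otimes a,\qquad (\div M)_i=\partial_jM_{ij}, \]
and $\PP$ is the Leray projector.

Fix a radial $\psi\in C_c^\infty(B_1)$ with $\psi\ge0$ and integral one. Let $\psi_r=r^{-3}\psi(\cdot/r)$ and $J_rf=\psi_r*f$. The operator $S_\lambda$ has symbol $\chi_0(\xi/\lambda)$, where $\chi_0$ is smooth and radial, equals $1$ on $B_1$ and vanishes outside $B_2$. We write $S=S_1$. Appendix \ref{s:mult} defines operators $\mathcal R$ and $Y_r$, with values in symmetric matrices, such that
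\begin{equation}\label{e:Y}
\div\mathcal Rf=f-\av f,\qquad \div Y_rf=f-J_rf,\qquad \|Y_rf\|_0\le Cr\sup_{|y|\le r}\|d_yf\|_0.
\end{equation}

\begin{defn}
An \emph{Euler--Reynolds flow} is a pair $(v,R)$, where $v$ is continuous in $(x,t)$, divergence-free and of zero mean, $R$ is a bounded measurable symmetric matrix field, and
\[ \partial_tv+\PP\div(v\otimes v+R)=0 \]
in distributions. If $R=0$ and $v(0)=\vin$, then $v$ is a \emph{weak solution} of \eqref{e:euler}.
\end{defn}

Adding a scalar function times $\Id$ to $R$ does not change the equation. If $v$ and $R$ are Lipschitz in space, then
\begin{equation}\label{e:enid}
\frac{\mathrm d}{\mathrm dt}\|v\|_{L^2}^2=2\av{R:\nabla v}.
\end{equation}

\section{Outline of the convex integration scheme}\label{s:outline}
\subsection{Parameters and their restrictions}
Fix $0<\beta<1/3$, $M\ge1$ and $0<\sigma\le1/4$, and let
\[ \theta=\frac{1+3\beta}2,\qquad \alpha=\frac{1-3\beta}3,\qquad \kappa=\frac\sigma{20}. \]
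The remaining parameters depend on a single large integer $n$:
\[ \Lambda=n^2,\qquad \eps=\Lambda^{-3\beta},\qquad \tau=\Lambda^{-\alpha},\qquad \delta=\Lambda^{-2}. \]
We will use that $3\beta<\theta<1$ and that $\Lambda^{\alpha-1}=o(\eps)$ as $n\to\infty$.

\subsection{Euler--Reynolds flows with the exact initial datum}
Let $\ell(t)=t^{1/(1-\beta)}$, so that $\ell^\beta=\ell/t=t^{\gamma/2}$. The next two propositions are proved in Section \ref{s:start}. In both we assume $[\vin]_\beta\le1$.

\begin{prop}\label{p:V}
There are $a_0\in(0,1)$ and $C_0$, depending only on $\beta$, with the following property. For each $a\in(0,a_0]$ there is an Euler--Reynolds flow $(V,Q)$ on $\T^3\times[0,\infty)$ that vanishes for $t\ge a$ and satisfies $V(0)=\vin$ and
\[ [V(t)]_\beta\le C_0,\qquad \|\nabla V(t)\|_0\le\frac{C_0a}t,\qquad \|Q(t)\|_0+\ell(t)\|\nabla Q(t)\|_0\le C_at^\gamma. \]
\end{prop}

\begin{prop}\label{p:start}
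For each $c>0$ there is an Euler--Reynolds flow $(\bar v,\bar R)$ on $\T^3\times[0,\infty)$ with $\bar v(0)=\vin$ such that, for some $C_c$ and all $t$,
\begin{gather*}
[\bar v(t)]_\beta+[\bar R(t)]_{2\beta}\le C_c,\qquad 0\le\bar R\le C_c\min(t^\gamma,1)\,\Id,\\
\|\bar v(t)\|_{L^2}^2+\av{\tr\bar R(t)}\le\|\vin\|_{L^2}^2+\frac c2\min(t^\gamma,1).
\end{gather*}
\end{prop}

\subsection{The main iterative proposition}
We state the step at unit scale, on a torus of any period. Given a flow $(v,R)$ on $\T_L\times[0,\infty)$ and a function $e$, the \emph{energy gap} is $g(t)=e(t)-\|v(t)\|_{L^2}^2$. We assume that $g(0)=0$ and that, for all $y$, $s$ and $t$,
\begin{gather}
|d_yv|\le(1+|y|)^\theta,\qquad g\le1,\label{I1}\\
0\le R\le Mg\,\Id,\qquad \av{\tr R}\le(1-\sigma)g,\label{I2}\\
g(t)<\kappa\implies[v(t)]_\beta\le\delta\ \text{ and }\ [R(t)]_{2\beta}\le\delta,\label{I3}\\
|e(t)-e(s)|\le\delta|t-s|^\gamma.\label{I4}
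\end{gather}

\begin{prop}\label{p:step}
There are $n_0$ and $C_1$, depending only on $\beta,M,\sigma$, such that the following holds for $n\ge n_0$ and all $L\in\mathbb N$. Under \eqref{I1}--\eqref{I4} there are two Euler--Reynolds flows $(v^\pm,R^\pm)$ on $\T_L\times[0,\infty)$, with gaps $g^\pm$, such that:
\begin{enumerate}
\item $|v^\pm-v|\le C_1$, $\ |d_yv^\pm|\le\eps^{1/2}(1+n^3|y|)^\theta$, and $g^\pm\le\eps$;
\item $R^\pm$ and $g^\pm$ satisfy \eqref{I2};
\item at each time, either $(v^\pm,R^\pm)=(v,R)$, or $g>0$ and $g^\pm\ge\kappa\eps$;
\item $\|v^+-v^-\|_{L^2}^2\ge\kappa$ at each time when $g\ge\kappa$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:free} and Corollary \ref{c:main}}
We use the symmetry
\begin{equation}\label{e:sym}
(v,R,e)\mapsto\big(\mu v(x,\mu t),\ \mu^2R(x,\mu t),\ \mu^2e(\mu t)\big).
\end{equation}
It changes only the constants $c$, $C_*$ and $t_*$ in the hypotheses, so we may suppose $[\vin]_\beta\le1$.

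\emph{The starting flow.} We first find $(\bar v,\bar R)$ with $\bar v(0)=\vin$ and $\sup_t([\bar v]_\beta+[\bar R]_{2\beta})<\infty$ that satisfies \eqref{I2} for some $M$ and $\sigma$. Call its gap $\bar g$.

For Theorem \ref{t:main}, use Proposition \ref{p:start}. By \eqref{e:lower}, $\bar g-\av{\tr\bar R}\ge\frac c2\min(t^\gamma,1)$. This dominates a fixed multiple of $\|\bar R\|_0$, so \eqref{I2} follows.

For Theorem \ref{t:free}, use Proposition \ref{p:V} with $a\le t_*$, and put $\bar v=V$ and $\bar R=Q+\|Q(t)\|_0\Id$. By \eqref{e:enid}, $\|V(t)\|_{L^2}^2\le e(0)+C_a't^\gamma$. Hence \eqref{I2} holds for $t\le a$ once $C_*$ is large. For $t\ge a$ we have $\bar R=0$ and $\bar g=e\ge0$.

In both cases $\bar g$ is bounded, $\bar g(0)=0$, and $\bar g(t_0)>0$ for some $t_0$.

\emph{The iteration.} Fix $n\ge n_0$ so large that $2C_1\sum_{j\ge1}\eps^{j/2}<\kappa^{1/2}$. The symmetry \eqref{e:sym} preserves $M$ and $\sigma$. Applying it with $\mu$ small, we may suppose that $\bar g\le1$ and that $[\bar v]_\beta$, $[\bar R]_{2\beta}$ and $[e]_\gamma$ are at most $\delta$. Let
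\[ \ell_q=n^{-3q},\qquad U_q=\ell_q^\beta,\qquad\text{so that}\quad U_{q+1}^2=\eps U_q^2. \]
Starting from $(v_0,R_0)=(\bar v,\bar R)$, we construct flows $(v_q,R_q)$ on $\T^3$, with gaps $g_q$ and $v_q(0)=\vin$, that satisfy \eqref{I2} and
\begin{gather}
|d_yv_q|\le U_q(1+|y|/\ell_q)^\theta,\qquad g_q\le U_q^2,\label{e:q1}\\
\text{at each time, either }(v_q,R_q)=(\bar v,\bar R)\text{ or }g_q\ge\kappa U_q^2.\label{e:q2}
\end{gather}
These hold for $q=0$. Given $(v_q,R_q)$, consider on $\T_L$, $L=n^{3q}$, the triple
\[ U_q^{-1}v_q(\ell_qx,\ell_q^{1-\beta}t),\qquad U_q^{-2}R_q(\ell_qx,\ell_q^{1-\beta}t),\qquad U_q^{-2}e(\ell_q^{1-\beta}t). \]
This rescaling preserves the equation and the seminorms $[v]_\beta$, $[R]_{2\beta}$ and $[e]_\gamma$. Thus \eqref{I4} holds, \eqref{e:q1} gives \eqref{I1}, and \eqref{e:q2} gives \eqref{I3}. Apply Proposition \ref{p:step}, choose a sign, and scale back. The first three conclusions give all the inductive properties at step $q+1$, together with $|v_{q+1}-v_q|\le C_1U_q$.

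Hence $v_q$ converges uniformly to some $v$, while $R_q\to0$ and $g_q\to0$. So $v$ is a weak solution with datum $\vin$ and energy $e$. For $\ell_{q+1}<|y|\le\ell_q$,
\[ |d_yv|\le2U_q+2C_1\sum_{j\ge q}U_j\le C|y|^\beta, \]
with $C$ independent of $q$. Thus $v$ is bounded in $C^\beta(\T^3)$. By \eqref{e:low} and the equation, $\|\partial_tS_\lambda v\|_0\le C\lambda^{1-\beta}$. Also $\|v-S_\lambda v\|_0\le C\lambda^{-\beta}$. Taking $\lambda=|t-s|^{-1}$ gives $\|v(t)-v(s)\|_0\le C|t-s|^\beta$.

\emph{Non-uniqueness.} By \eqref{e:q2}, $g_q(t_0)\ge\kappa U_q^2$ as soon as $\kappa U_q^2\le\bar g(t_0)$. Suppose two sequences of signs first differ at such a step $q$. By the fourth conclusion of Proposition \ref{p:step}, the $L^2$ distance of their limits at time $t_0$ is at least $\kappa^{1/2}U_q-2C_1\sum_{j>q}U_j>0$. This gives uncountably many solutions, and proves both theorems. \qed

\begin{proof}[Proof of Corollary \ref{c:main}]
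In the first statement, the conditions on $h$ imply \eqref{e:lower}, so they are sufficient. They are necessary by Theorems \ref{t:known}(2) and \ref{t:sharp}. The second statement follows from Theorem \ref{t:main}, and from Theorem \ref{t:sharp} with $h=0$ combined with Theorem \ref{t:known}(1). For the third, Theorem \ref{t:free} brings any datum to rest by time $T/2$. Do this for the first datum and for the negative of the second, and reverse the latter solution by $v\mapsto-v(x,T-t)$.
\end{proof}

\subsection{Proof sketch for Proposition \ref{p:step}}
\begin{enumerate}
\item We mollify at unit scale. The commutator is positive, and the mean of its trace is exactly the energy removed.
\item We divide time into intervals of length $\tau$, and act only on those where the gap is at least about $\eps/2$. In particular nothing is changed near $t=0$.
\item On each such interval, a corrector moves the stress away from the endpoints. It increases the mean trace only slightly.
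\item Mikado flows of frequency $\Lambda$ cancel the stress and fill the gap up to $2\kappa\eps$. All new errors are $O(\Lambda^{\alpha-1})$.
\item We undo the mollification next to the intervals that were left alone.
\end{enumerate}

\section{The iterative step}\label{s:step}
In Sections \ref{s:step}--\ref{s:energy}, implicit constants depend on $\beta,M,\sigma$ and the number of derivatives, but not on $n$ or $L$. The symbol $o(\cdot)$ refers to $n\to\infty$, with the same uniformity. Subscripts on $v$, $R$ and $g$ now number the stages of a single step.

\subsection{Mollification}
Define the Euler--Reynolds flow
\[ v_1=J_1v,\qquad R_1=J_1R+J_1(v\otimes v)-v_1\otimes v_1\ge0, \]
and let $g_1$ be its gap. By \eqref{I2},
\begin{equation}\label{e:margin}
g_1-\av{\tr R_1}=g-\av{\tr R}\ge\sigma g.
\end{equation}
By \eqref{I1} and \eqref{I3}, $|d_yv|^2\lesssim g+\delta^2$ for $|y|\le1$. The commutator in $R_1$ is unchanged when a constant is subtracted from $v$. Therefore, for all $k\ge0$,
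\begin{equation}\label{e:moll}
\|\nabla v_1\|_k\lesssim1,\qquad[v_1]_\theta\lesssim1,\qquad\|R_1\|_k\lesssim g+\delta^2,\qquad g\le g_1\lesssim g+\delta^2.
\end{equation}
Moreover $g_1=g+O(\delta^2)$ when $g<\kappa$. From \eqref{e:enid}, \eqref{I4} and Gr\"onwall's inequality,
\begin{equation}\label{e:slow}
|g_1(t)-g_1(s)|\lesssim\tau g_1(s)+\delta\qquad\text{for }|t-s|\le3\tau.
\end{equation}

Let $I_i=[i\tau,(i+1)\tau]$ and $G_i=g_1(i\tau)$. We call $I_i$ \emph{active} if $G_i\ge\eps/2$. Let $\mathcal A$ be the complement in $[0,\infty)$ of the union of the inactive intervals. Since $g(0)=0$, the interval $I_0$ is inactive. By \eqref{e:slow}, on $I_i$ and its two neighbours,
\begin{equation}\label{e:act}
g_1=(1+o(1))G_i\ \text{ if $I_i$ is active},\qquad g_1\le(\tfrac12+o(1))\eps\ \text{ if it is not}.
\end{equation}
On an active interval we have either $g\ge\kappa$ or $g=g_1-O(\delta^2)$. In both cases $g\ge\eps/5$ and $g\gtrsim g_1$. Averaging these two bounds in \eqref{e:margin}, we find a constant $c_1\in(0,1)$ such that
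\begin{equation}\label{e:trace}
\av{\tr R_1}\le(1-c_1)g_1-2\kappa\eps\qquad\text{on active intervals}.
\end{equation}

\subsection{Concentrating the stress in time}
Let $s_0=c_1/10$, and fix $\zeta\in C_c^\infty((s_0,1-s_0))$ with $\int\zeta^2=1$ and $\zeta^2\le1+c_1/2$. Put $\zeta_i(t)=\zeta(t/\tau-i)$.

Fix an active interval $I_i$. In this subsection norms include a supremum over $I_i$, and $D_t=\partial_t+v_1\cdot\nabla$. Let $X(s)=X(s;x,t)$ be the trajectory of $v_1$ with $X(t)=x$. For a matrix field $F$, define
\[ \mathsf AF(x,t)=\frac1\tau\int_{I_i}F(X(s),s)\dd s,\qquad \mathsf TF(x,t)=\int_{i\tau}^t(F-\zeta_i^2\mathsf AF)(X(s),s)\dd s. \]
Then $D_t\mathsf AF=0$ and $D_t\mathsf TF=F-\zeta_i^2\mathsf AF$, and $\mathsf TF$ vanishes at both ends of $I_i$. By \eqref{e:moll},
\[ \|\mathsf AF\|_k\lesssim\|F\|_k,\qquad\|\mathsf TF\|_k\lesssim\tau\|F\|_k. \]

Let $B_{v_1}$ be the operator of Lemma \ref{l:lin}, and set
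\[ \mathcal F(Z)=R_1-B_{v_1}Z-(\PP\div Z)^{\otimes2}. \]
By that lemma, $v_1+\PP\div Z$ is an Euler--Reynolds flow with stress $\mathcal F(Z)-D_tZ$. Also $\|\mathcal F(Z)-\mathcal F(Z')\|_k\lesssim\|Z-Z'\|_{k+2}$ on bounded subsets of $C^{k+2}$. Define $Z_0=0$ and $Z_{j+1}=\mathsf T\mathcal F(Z_j)$. Since $\|R_1\|_k\lesssim G_i\lesssim1$, induction on $j$ gives, for all $k$,
\[ \|Z_j\|_k\lesssim_j\tau G_i,\qquad\|Z_{j+1}-Z_j\|_k\lesssim_j\tau^{j+1}G_i. \]
We stop at $j_*=\lceil1/\alpha\rceil$ and put
\[ u=\PP\div Z_{j_*+1},\qquad v_2=v_1+u,\qquad A_i=\mathsf A\mathcal F(Z_{j_*}). \]
On $I_i$ the stress of $v_2$ is
\begin{equation}\label{e:R2}
R_2=\zeta_i^2A_i+R^{\rm New},\qquad R^{\rm New}=\mathcal F(Z_{j_*+1})-\mathcal F(Z_{j_*}),\qquad\|R^{\rm New}\|_0\lesssim\Lambda^{-1}G_i.
\end{equation}
On inactive intervals we set $u=0$ and $A_i=0$. Then $u$ is continuous in time.

\begin{lem}\label{l:A}
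On an active interval $I_i$,
\begin{gather}
\|u\|_k\lesssim\tau G_i,\qquad\|A_i\|_k\lesssim G_i,\qquad e-\|v_2\|_{L^2}^2=(1+o(1))G_i,\label{e:A1}\\
A_i\ge-o(G_i)\Id,\qquad\zeta_i^2\av{\tr A_i}\le(1-\tfrac{c_1}2+o(1))G_i-2\kappa\eps.\label{e:A2}
\end{gather}
Moreover $\av{\tr A_i}$ is independent of time.
\end{lem}
\begin{proof}
The first two bounds follow from those on $Z_j$. The third follows from \eqref{e:act} and $\av{v_1\cdot u}=-\av{\nabla v_1:Z_{j_*+1}}$. Next, $A_i=\mathsf AR_1+O(\tau G_i)$ and $\mathsf AR_1\ge0$. The flow preserves volume, so $\av{\mathsf AF}$ is the time average of $\av F$ over $I_i$. Now \eqref{e:A2} follows from \eqref{e:trace}, \eqref{e:act} and $\zeta^2\le1+c_1/2$.
\end{proof}

In particular, $v_2$ satisfies the same bounds as $v_1$ in \eqref{e:moll}. For the rest of the step, $D_t=\partial_t+v_2\cdot\nabla$. Thus $D_tA_i=u\cdot\nabla A_i$.

\subsection{Cutoffs and the energy gap}
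Fix $\eta\in C_c^\infty((0,1);[0,1])$ with $\eta=1$ on $[s_0/8,1-s_0/8]$, and let
\[ \eta_i(x,t)=\eta\Big(\frac t\tau-i+\frac{s_0}2\sin\frac{x_1}L\Big). \]
These functions have disjoint supports, and $\eta_i=1$ wherever $\zeta_i\ne0$. At a given time, $\sum_i\eta_i^2<1$ only if $\sin(x_1/L)$ lies in a certain interval of length $1/2$. Hence
\[ \frac23\le\sum_i\av{\eta_i^2}\le1. \]
As $v_2$ has zero mean, $|v_2|\lesssim L^\theta\le L$. It follows that $\|\eta_i\|_k+\tau\|D_t\eta_i\|_0\lesssim1$.

Let $\omega(t)\in[0,1]$ be smooth and supported in $\mathcal A$, with $|\omega'|\lesssim\tau^{-1}$, and equal to $1$ at distance at least $s_0\tau$ from the inactive intervals. Then $\omega=1$ wherever $\zeta_iA_i\neq0$.

Put $\tilde e(t)=\int_t^{t+1}e$, so that $|\tilde e-e|\le\delta$ and $|\tilde e'|\le\delta$. Define $\rho(t)$ on $\mathcal A$ by
\begin{equation}\label{e:rho}
3\rho\sum_i\av{\eta_i^2}=\tilde e-\|v_2\|_{L^2}^2-2\kappa\eps-\sum_i\zeta_i^2\av{\tr A_i}.
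\end{equation}
This function is locally Lipschitz. By Lemma \ref{l:A}, \eqref{e:enid} and \eqref{e:R2}, on an active interval $I_i$,
\begin{equation}\label{e:rhobd}
G_i\lesssim\rho\lesssim G_i,\qquad|\rho'|\lesssim\tau^{-1}G_i.
\end{equation}

\subsection{Mikado flows and the velocity increment}
\begin{lem}[\cite{DS}; see also {\cite[Lemma 5.1]{BDSV}}]\label{l:mikado}
For any compact set $\mathcal N$ of positive definite symmetric matrices, there is a smooth $W:\mathcal N\times\T^3\to\R^3$ such that $W=W(\mathsf C,\cdot)$ satisfies
\[ \div W=0,\qquad\div(W\otimes W)=0,\qquad\av W=0,\qquad\av{W\otimes W}=\mathsf C. \]
\end{lem}

In Fourier series,
\[ W=\sum_{k\ne0}a_k(\mathsf C)\ee^{\ii k\cdot x},\qquad W\otimes W=\mathsf C+\sum_{k\ne0}C_k(\mathsf C)\ee^{\ii k\cdot x},\qquad a_k\cdot k=0,\quad C_kk=0. \]
The coefficients and their derivatives decay faster than any power of $|k|$.

Let $\Phi_i$ solve $D_t\Phi_i=0$ with $\Phi_i(x,i\tau)=x$. For $|t-i\tau|\le2\tau$ we have $\|\nabla\Phi_i-\Id\|_N\lesssim\tau$ and $\|D_t\nabla\Phi_i\|_0\lesssim1$. By Lemma \ref{l:A} and \eqref{e:rhobd}, the matrices
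\[ \mathsf C_i=\nabla\Phi_i\big(\Id+\rho^{-1}\zeta_i^2A_i\big)\nabla\Phi_i^{\mathsf T} \]
lie in the interior of a fixed compact set $\mathcal N$ as in Lemma \ref{l:mikado}. They satisfy $\|\mathsf C_i\|_N+\tau\|D_t\mathsf C_i\|_0\lesssim1$. The principal part of the increment is
\[ w^{\rm(p)}=\omega\rho^{1/2}\sum_i\eta_i\,(\nabla\Phi_i)^{-1}W(\mathsf C_i,\Lambda\Phi_i)=\sum_i\sum_{k\ne0}b_{i,k}\ee^{\ii\Lambda k\cdot\Phi_i}. \]
It is defined on $\T_L$ because $\Lambda L$ is an integer. Put $\xi_{i,k}=\nabla\Phi_i^{\mathsf T}k$. Then, for all $N$ and $m$,
\begin{equation}\label{e:b}
b_{i,k}\cdot\xi_{i,k}=0,\qquad\|b_{i,k}\|_N+\tau\|D_tb_{i,k}\|_0\lesssim_{N,m}|k|^{-m}.
\end{equation}
We obtain a divergence-free increment $w$ from a real symmetric potential:
\[ Z^w=\sum_i\sum_{k\ne0}\frac{b_{i,k}\otimes\xi_{i,k}+\xi_{i,k}\otimes b_{i,k}}{\ii\Lambda|\xi_{i,k}|^2}\,\ee^{\ii\Lambda k\cdot\Phi_i},\qquad w=\PP\div Z^w. \]
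Finally, we set
\[ z=(1-\omega)(v-v_1),\qquad v^\pm=v_2\pm w+z. \]
These fields are continuous, and $v^\pm=v$ outside $\mathcal A$. Outside $\mathcal A$ we put $R^\pm=R$. Since $-W$ has the same properties as $W$, it is enough to estimate $v^+$.

\section{Estimates of the stress error terms}\label{s:stress}
We call a field \emph{oscillatory} if it has the form $F=\sum_{i}\sum_{k\ne0}f_{i,k}\ee^{\ii\Lambda k\cdot\Phi_i}$, where $f_{i,k}$ is supported in the support of $\eta_i$ and $\|f_{i,k}\|_N\lesssim_{N,m}|k|^{-m}$ for all $N,m$.

\begin{lem}\label{l:osc}
Let $F$ be oscillatory, and let $T$ be a homogeneous multiplier of degree $-1$. Then
\[ \|F\|_\alpha\lesssim\Lambda^\alpha,\qquad\|F\|_1\lesssim\Lambda,\qquad\|SF\|_0+\|T(1-S)F\|_0\lesssim\Lambda^{\alpha-1}. \]
\end{lem}
\begin{proof}
The first two bounds follow by differentiation and interpolation. For the third, substitute
$\ee^{\ii\Lambda k\cdot\Phi_i}=(\ii\Lambda|\xi_{i,k}|^2)^{-1}\xi_{i,k}\cdot\nabla\ee^{\ii\Lambda k\cdot\Phi_i}$.
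This gives $F=\Lambda^{-1}(\div F_1+F_2)$ with $F_1$ and $F_2$ oscillatory. Now apply \eqref{e:high}.
\end{proof}

\begin{lem}\label{l:w}
We have $\|w-w^{\rm(p)}\|_0\lesssim\Lambda^{\alpha-1}$, $\|w\|_0\lesssim1$ and $\|w\|_1\lesssim\Lambda$.
\end{lem}
\begin{proof}
By \eqref{e:b}, the fields $w^{\rm(p)}$, $\div w^{\rm(p)}$, $\Lambda Z^w$ and $\Lambda(\div Z^w-w^{\rm(p)})$ are oscillatory. Hence so is $\div\div Z^w$. It remains to bound
\[ \div Z^w-w=\nabla\Delta^{-1}\div\div Z^w. \]
By Lemma \ref{l:osc} and \eqref{e:high}, its $(1-S)$ part is $O(\Lambda^{\alpha-1})$ in $C^0$ and $O(\Lambda^\alpha)$ in $C^1$. By \eqref{e:ker}, its $S$ part is $O(\|Z^w\|_0)=O(\Lambda^{-1})$ in $C^1$.
\end{proof}

\begin{prop}\label{p:stress}
On $\mathcal A$, the field $v^+$ is an Euler--Reynolds flow with a stress $R_4$ satisfying $\|R_4\|_0\lesssim\Lambda^{\alpha-1}$.
\end{prop}
\begin{proof}
By Lemma \ref{l:lin}, $v_2+w$ has the stress $R_2-D_tZ^w-B_{v_2}Z^w-w\otimes w$. The phases are transported, so \eqref{e:b} and Lemma \ref{l:lin} give
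\[ \|D_tZ^w\|_0\lesssim(\tau\Lambda)^{-1}=\Lambda^{\alpha-1},\qquad\|B_{v_2}Z^w\|_0\lesssim\|Z^w\|_\alpha\lesssim\Lambda^{\alpha-1}. \]
The supports of the $\eta_i$ are disjoint, and $\omega\eta_i=1$ wherever $\zeta_iA_i\neq0$. Therefore
\begin{equation}\label{e:ww}
w^{\rm(p)}\otimes w^{\rm(p)}=\omega^2\rho\sum_i\eta_i^2\,\Id+\sum_i\zeta_i^2A_i+\Omega,
\end{equation}
where $\Omega$ is oscillatory with coefficients $\omega^2\rho\eta_i^2(\nabla\Phi_i)^{-1}C_k(\mathsf C_i)(\nabla\Phi_i)^{-\mathsf T}$. These annihilate $\xi_{i,k}$, so $\div\Omega$ is oscillatory too. The first term of \eqref{e:ww} is a pressure, and the second cancels the main term of \eqref{e:R2}. We may thus give $v_2+w$ the stress
\[ R_3=R^{\rm New}-D_tZ^w-B_{v_2}Z^w-\big(w^{\otimes2}-(w^{\rm(p)})^{\otimes2}\big)-S\Omega-\mathcal R(1-S)\div\Omega. \]
By Lemmas \ref{l:osc} and \ref{l:w}, $\|R_3\|_0\lesssim\Lambda^{\alpha-1}$.

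Next, subtract the equations for $v$ and $v_1$, and use $v-v_1=\div Y_1v$. This shows that $v^+$ has the stress
\[ R_4=R_3+\omega'Y_1v+(1-\omega)\big((v-v_1)^{\otimes2}+R-R_1\big)-(u+w)\otimes z-z\otimes(u+w)-z\otimes z. \]
Where $\omega<1$, \eqref{e:act} gives $g\le g_1\le\eps<\kappa$. By \eqref{I3} and \eqref{e:Y}, at these times
\begin{equation}\label{e:small}
\|v-v_1\|_0+\|Y_1v\|_0+\|R-R_1\|_0\lesssim\delta.
\end{equation}
Hence $\|R_4-R_3\|_0\lesssim\delta/\tau\le\Lambda^{-1}$.
\end{proof}

We define $R^+=R_4+\frac1{10}\kappa\eps\,\Id$ on $\mathcal A$. Since $v^+$ is continuous in time, $(v^+,R^+)$ is an Euler--Reynolds flow on all of $[0,\infty)$. Since $\Lambda^{\alpha-1}=o(\eps)$, for large $n$ we have
\begin{equation}\label{e:Rplus}
0\le R^+\le\tfrac15\kappa\eps\,\Id\qquad\text{on }\mathcal A.
\end{equation}

\section{Energy iteration}\label{s:energy}
\begin{prop}\label{p:energy}
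For large $n$, we have $\kappa\eps\le g^+\le\eps$ on $\mathcal A$.
\end{prop}
\begin{proof}
First, $\av{v_2\cdot w}=-\av{\nabla v_2:Z^w}=O(\Lambda^{-1})$. By \eqref{e:small}, the terms involving $z$ contribute $O(\delta)$ to the energy. Here we use $\av{v_1\cdot z}=-(1-\omega)\av{\nabla v_1:Y_1v}$. Take the mean trace of \eqref{e:ww}. Since $\av\Omega=\av{S\Omega}$, Lemmas \ref{l:osc} and \ref{l:w} and the definition \eqref{e:rho} give
\begin{equation}\label{e:wen}
\|w\|_{L^2}^2=\omega^2\big(e-\|v_2\|_{L^2}^2-2\kappa\eps\big)+o(\eps).
\end{equation}
Consequently
\[ g^+=2\kappa\eps\,\omega^2+(1-\omega^2)\big(e-\|v_2\|_{L^2}^2\big)+o(\eps). \]
A time in $\mathcal A$ with $\omega<1$ lies in an active interval next to an inactive one. There $e-\|v_2\|_{L^2}^2=(\frac12+o(1))\eps$, by \eqref{e:act} and \eqref{e:A1}. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:step}]
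Outside $\mathcal A$ the flow is unchanged and $g\le\eps$. On $\mathcal A$ we have $g\ge\eps/5$, and Proposition \ref{p:energy} and \eqref{e:Rplus} imply \eqref{I2} for the new flow. This proves the second and third conclusions and the bound $g^\pm\le\eps$.

The bound $|v^\pm-v|\lesssim1$ follows from \eqref{I1}, \eqref{e:A1} and Lemma \ref{l:w}. That lemma also gives $[w]_\theta\lesssim\Lambda^\theta$, while $[v_2]_\theta\lesssim1$ and $|z|\lesssim\delta$. So
\[ |d_yv^\pm|\lesssim\delta+\Lambda^\theta|y|^\theta. \]
On the other hand,
\[ \eps^{1/2}(1+n^3|y|)^\theta\ge\tfrac12\big(\eps^{1/2}+\Lambda^{3(\theta-\beta)/2}|y|^\theta\big). \]
We have $\delta=o(\eps^{1/2})$, and $3(\theta-\beta)/2>\theta$ because $\theta>3\beta$. The first conclusion follows for large $n$.

Finally, if $g\ge\kappa$ then $\omega=1$. By \eqref{e:wen} and \eqref{e:A1}, $\|w\|_{L^2}^2\ge\kappa/2$. Since $v^+-v^-=2w$, this is the fourth conclusion.
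\end{proof}

\section{Construction of the starting flows}\label{s:start}
In this section, implicit constants depend only on $\beta$ unless marked otherwise.

\subsection{Proof of Proposition \ref{p:V}}
We alternate exact evolution and mollification. Let $u$ be a smooth Euler solution on any torus $\T_L$, and put $\mathcal X=[u]_\beta+\|\nabla u\|_{1/2}$. We claim that
\begin{equation}\label{e:press}
\|\nabla p\|_{1+1/2}\lesssim\mathcal X^2.
\end{equation}
For $(1-S)\nabla p$ this follows from $-\Delta p=\tr(\nabla u)^2$ and \eqref{e:high}. In the formula $S\nabla p=-S\nabla\Delta^{-1}\div\div(u\otimes u)$, evaluated at $x$, we may replace $u$ by $u-u(x)$. Then \eqref{e:ker} bounds it and its derivatives by $C[u]_\beta^2$, because $2\beta<1$.

Along trajectories, $u$ and $\nabla u$ change at the rates $-\nabla p$ and $-(\nabla u)^2-\nabla^2p$. So \eqref{e:press} gives $\mathcal X(t)\le\mathcal X(0)+C\int_0^t\mathcal X^2$. By the classical continuation criterion \cite{MB}, smooth data with $\mathcal X\lesssim1$ therefore have solutions with $\mathcal X+\|\nabla p\|_0\lesssim1$, on a time interval independent of $L$.

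Let $r_j=2^{-j}$ and $t_j=ar_j^{1-\beta}$. Suppose that $j\ge1$ and
\begin{equation}\label{e:Vind}
V(t_j)=J_{r_j}f\quad\text{for some divergence-free $f$ with}\quad|d_yf|\le|y|^\beta+r_j^\beta.
\end{equation}
We define $V$ on $[t_j,t_{j-1}]$, measuring lengths in units of $r_j$ and velocities in units of $r_j^\beta$. In these units the interval has length comparable to $a$, and $V(t_j)$ has $\mathcal X\lesssim1$. For small $a$, let $u$ be the Euler solution starting from $V(t_j)$.

The velocity of each particle changes by $O(a)$. Two particles with final separation $y$ had an initial separation $y_0$ with $|y_0-y|\lesssim a\min(|y|,|y|^\beta)$. Since $2\beta<1$, this gives $|y_0|^\beta\le|y|^\beta+Ca$. Hence, for $a\le a_0$,
\begin{equation}\label{e:modu}
|d_yu|\le|y|^\beta+1+Ca\le|y|^\beta+2^\beta.
\end{equation}
Let $\chi(t)$ increase from $0$ to $1$ over the interval, with $|\chi'|\lesssim1/a$. Set
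\begin{align*}
V&=(1-\chi)u+\chi J_2u,\\
Q&=\chi\big(J_2(u\otimes u)-(J_2u)^{\otimes2}\big)+\chi(1-\chi)(u-J_2u)^{\otimes2}+\chi'Y_2u.
\end{align*}
This is an Euler--Reynolds flow with $[V]_\beta+\|\nabla V\|_0\lesssim1$ and $\|Q\|_1\lesssim1/a$. By \eqref{e:modu}, it satisfies \eqref{e:Vind} at time $t_{j-1}$. In the last step, $j=1$, we replace $J_2$ by the spatial mean and $Y_2$ by $\mathcal R$. Then $V(t_0)=0$, and we extend by zero past $t_0=a$. In the original units, these bounds are those of the proposition.

Start this procedure at a large index $j$ with $f=\vin$, and let $j\to\infty$. The fields $V$ are bounded in $C^\beta$ and, by the equation, equicontinuous in time. Along a subsequence, $V$ converges uniformly and $Q$ converges weakly-$*$. The limit has $V(0)=\vin$ and satisfies the same bounds, once we set $Q=0$ on a null set of times. \qed

\subsection{A damped equation and its local energy}
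Fix $a$ so that the operator norm of $\nabla V(t)$ is at most $\gamma/(4t)$. The stress $Q$ is then of size $t^\gamma$, with a constant that is not small. We remove it by adding a field $w$, at the price of a stress that is small in $L^1$.

Let $\nu\in(0,1)$, and let $N_1,N_2\ge1$ be chosen below. Put
\[ r=N_2\ell(t),\qquad\bar r=N_1r,\qquad H=1-J_r,\qquad\Sigma=\frac\nu r\,Y_r\big(|Hw|Hw\big) \]
for $t\le1$, and $\Sigma=0$ for $t>1$. Thus $\div\Sigma=\frac\nu rH(|Hw|Hw)$ for $t\le1$. For a small $t_0>0$, let $\mu=\ell(t_0)$ and solve
\begin{equation}\label{e:w}
\partial_tw+\PP\div\big(w\otimes J_\mu w+w\otimes V+V\otimes w-Q+\Sigma\big)=\mu\Delta w,\qquad w(t_0)=0.
\end{equation}
We have $\av{w\cdot\div\Sigma}\ge0$ and $\|\div\Sigma\|_{L^2}\lesssim r^{-1}\|w\|_{H^1}^2$. As for Leray's regularisation, the Galerkin method gives a global solution. Locally in time it lies in $L^\infty H^1\cap L^2H^2$, with $\partial_tw\in L^2L^2$.

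Let $\Pi_s(x)=\pi^{-2}s(s^2+|x|^2)^{-2}$ be the Poisson kernel on $\R^3$, and define
\[ E(y,t)=\big(\Pi_{\bar r}*|w|^2\big)(y),\qquad m(t)=\max_yE(y,t). \]

\begin{lem}\label{l:local}
There is $K=K(\beta)$ such that, for each $\nu$, one can choose $N_1$ and $N_2$ independently of $t_0$ with $m(t)\le Kt^\gamma$ on $[t_0,1]$.
\end{lem}
\begin{proof}
The function $m$ is absolutely continuous, and for almost every $t$ we have $m'(t)=\partial_tE(y,t)$ at any maximiser $y$. Fix such $t$ and $y$. Write $\Pi=\Pi_{\bar r}(\cdot-y)$, and let $|\cdot|_p$ be the norm in $L^p(\R^3,\Pi\dd x)$. We use the following facts:
\begin{itemize}
\item $|\nabla\Pi|\lesssim\Pi/\bar r$, and $\Pi$ varies by a bounded factor on balls of radius $\bar r$;
\item consequently $J_\mu$, $J_r$ and $r^{-1}Y_r$ are bounded in each norm $|\cdot|_p$;
\item $|V-V(y)|_3\lesssim\bar r^\beta$, because $3\beta<1$.
\end{itemize}

Three contributions to $\partial_tE$ are harmless at a maximum. The increase of $\bar r$ contributes a non-positive term, since $\Pi_{\bar r+s}*|w|^2=\Pi_s*E\le m$. The viscosity contributes at most $\mu\Delta_yE\le0$. Transport by the constant vector $V(y)$ contributes $-V(y)\cdot\nabla_yE=0$.

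The rest of the transport term is
\[ \int|w|^2\big(J_\mu w+V-V(y)\big)\cdot\nabla\Pi\dd x\lesssim\bar r^{-1}\big(|w|_3^3+\bar r^{3\beta}\big). \]
The terms $w\cdot\nabla V$ and $\div Q$ contribute at most $\frac\gamma{2t}m+Ct^{\gamma/2-1}m^{1/2}$.

For the damping, note that $|H(\Pi w)-\Pi Hw|\lesssim(r/\bar r)\,\Pi\,J_r|w|$. Hence
\[ -2\int\Pi\,w\cdot\div\Sigma\dd x\le-\frac{2\nu}r|Hw|_3^3+\frac C{\bar r}|w|_3^3. \]

The pressure solves $-\Delta p=\div\div G$, where
\[ G=w\otimes J_\mu w+w\otimes(V-V(y))+(V-V(y))\otimes w-Q+\Sigma. \]
Since $|Q|\lesssim\ell^{2\beta}\le\bar r^{2\beta}$, we have $|G|_{3/2}\lesssim|w|_3^2+\bar r^{2\beta}$. By Lemma \ref{l:poisson}, the pressure contributes at most $C\bar r^{-1}(|w|_3^3+\bar r^{3\beta})$.

Now $\|J_rw\|_0^2\lesssim N_1^3m$, so that $|w|_3^3\lesssim|Hw|_3^3+N_1^{9/2}m^{3/2}$. Choose $N_1$ to be a large multiple of $1/\nu$. Then the damping absorbs all the terms $C\bar r^{-1}|Hw|_3^3$. Also $\bar r^{3\beta-1}\le\ell^{3\beta-1}=t^{\gamma-1}$. We arrive at
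\[ m'\le\frac\gamma{2t}m+Ct^{\gamma/2-1}m^{1/2}+Ct^{\gamma-1}+\frac{CN_1^{7/2}}{N_2\,\ell}m^{3/2}. \]
As long as $m\le Kt^\gamma$, the right-hand side is at most
\[ t^{\gamma-1}\Big(\frac\gamma2K+CK^{1/2}+C+\frac{CN_1^{7/2}K^{3/2}}{N_2}\Big). \]
Choose first $K=K(\beta)$ and then $N_2$ so that this is at most $\gamma Kt^{\gamma-1}$. Then $m(t)\le K(t^\gamma-t_0^\gamma)$ for as long as $m\le Kt^\gamma$. By continuity this holds on all of $[t_0,1]$.
\end{proof}

\subsection{Proof of Proposition \ref{p:start}}
Write $\hat t=\min(t,1)$. The mean of $E$ is $\|w\|_{L^2}^2$, and $V=Q=0$ for $t\ge1$. Lemma \ref{l:local} and the energy inequality for \eqref{e:w} therefore give
\begin{equation}\label{e:glob}
\|w(t)\|_{L^2}^2\lesssim\hat t^\gamma,\qquad\|\Sigma(t)\|_{L^1}\lesssim\nu\hat t^\gamma,\qquad\mu\int_{t_0}^\infty\|\nabla w\|_{L^2}^2\dd t\lesssim1.
\end{equation}
These constants do not depend on $\nu$.

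\emph{The energy.} The sum $u=V+w$ solves
\[ \partial_tu+\PP\div(u\otimes u+\Sigma+F)=0,\qquad F=w\otimes(J_\mu w-w)-\mu\nabla w. \]
By \eqref{e:glob}, $\|F\|_{L^2_tL^1_x}\lesssim\mu^{1/2}$. Test the equation with $u$, and note that $\av{(\Sigma+F):\nabla w}\le0$. Since $\|\nabla V\|_0\lesssim1/t$ and $V=0$ for $t\ge1$, we obtain
\begin{equation}\label{e:uen}
\|u(t)\|_{L^2}^2\le\|V(t_0)\|_{L^2}^2+C\nu\hat t^\gamma+C(\mu/t_0)^{1/2}.
\end{equation}
The last term tends to zero with $t_0$.

\emph{Smoothing.} Let $s(t)=\nu\ell(\hat t)$ and $b(z)=(s'/s)z$. For $|z|\le s$ we have $|b(z)|\lesssim\nu\hat t^{\gamma/2}$. Define
\[ \bar v=J_su,\qquad\bar R=\int\psi_s(z)\big(u(x-z)+b(z)-\bar v(x)\big)^{\otimes2}\dd z+J_s\big(\Sigma+|\Sigma|\Id\big)\ge0. \]
We have $\partial_t\psi_{s}=-\div(b\psi_s)$ and $\int b\psi_s=0$. Also $\int\psi_s(z)\,b(z)\otimes u(x-z)\dd z$ is divergence-free. It follows that
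\[ \partial_t\bar v+\PP\div\big(\bar v\otimes\bar v+\bar R+J_sF\big)=0. \]
Since $u$ has zero mean,
\begin{equation}\label{e:total}
\|\bar v\|_{L^2}^2+\av{\tr\bar R}=\|u\|_{L^2}^2+\int\psi_s|b|^2\dd z+\av{\tr\Sigma+3|\Sigma|}\le\|u\|_{L^2}^2+C\nu\hat t^\gamma.
\end{equation}

\emph{Pointwise bounds.} For $t\le1$ the ratio $\bar r/s$ depends only on $\nu$ and $\beta$. By Lemma \ref{l:local}, the averages of $|w|^2$ and $|\Sigma|$ over any ball of radius $s$ are at most $C_\nu\hat t^\gamma$. For $t\ge1$ the same follows from \eqref{e:glob}. The oscillation of $V$ on such a ball is $O(\hat t^{\gamma/2})$, and $\bar R$ is unchanged when a constant is subtracted from $u$ in its first term. Placing derivatives on the mollifier, we get
\[ \|J_sw\|_0+s\|\nabla J_sw\|_0\le C_\nu\hat t^{\gamma/2},\qquad\|\bar R\|_0+s\|\nabla\bar R\|_0\le C_\nu\hat t^\gamma. \]
Since $\hat t^{\gamma/2}=(s/\nu)^\beta$, interpolation gives $[\bar v]_\beta+[\bar R]_{2\beta}\le C_\nu$. Also $\|\bar v-V\|_0\le C_\nu\hat t^{\gamma/2}$.

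\emph{The limit.} Let $t_0\to0$. Then $F\to0$, and the equation makes the fields $\bar v$ equicontinuous on compact subsets of $(0,\infty)$. Along a subsequence, $\bar v$ converges locally uniformly and $\bar R$ converges weakly-$*$. The limit is an Euler--Reynolds flow. The bound on $\bar v-V$ shows that it extends continuously to $t=0$ with value $\vin$.

The pointwise bounds pass to the limit, and \eqref{e:uen} and \eqref{e:total} give
\[ \|\bar v\|_{L^2}^2+\av{\tr\bar R}\le\|\vin\|_{L^2}^2+C\nu\hat t^\gamma \]
for almost every $t$. Set $\bar R=0$ at the exceptional times. Since $\bar v$ is continuous, the inequality then holds for all $t$. Choosing $\nu$ with $C\nu\le c/2$ completes the proof. \qed

\section{Sharpness of the energy gain}\label{s:sharp}
We prove Theorem \ref{t:sharp} using the shear flows of \cite{DM,BT} and the relative energy argument behind weak-strong uniqueness (see \cite{BDS}). Here $0<\beta<1$. Choose inductively times $t_j\to0$ and integers $\lambda_j$ such that
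\[ h(t_j)\le\ee^{-j^3}t_j^\gamma,\qquad N_j:=t_j\lambda_j^{1-\beta}\in[j,2j],\qquad\lambda_{j+1}\ge\ee^{j^3}\lambda_j. \]
This is possible because $t_j$ can be taken arbitrarily small. Let
\[ f_j(s)=\sum_{i\le j}\lambda_i^{-\beta}\sin(\lambda_is),\qquad f=\lim_{j\to\infty}f_j,\qquad\vin=(f(x_2),0,f(x_1)). \]
The series is lacunary, so $\vin\in C^\beta$. The field
\[ u_j(x,t)=\big(f_j(x_2),\ 0,\ f_j(x_1-tf_j(x_2))\big) \]
is a smooth Euler solution. Since $\|f_j'\|_0\lesssim\lambda_j^{1-\beta}$, it satisfies $\int_0^{t_j}\|\nabla u_j\|_0\dd t\lesssim j^2$.

Let $v$ be a weak solution as in the theorem, and let $j$ be large. Testing with $u_j$ gives, for $t\le t_j$,
\[ \|(v-u_j)(t)\|_{L^2}^2\le\|\vin-u_j(0)\|_{L^2}^2+h(t_j)+2\int_0^t\|\nabla u_j\|_0\|v-u_j\|_{L^2}^2\dd s. \]
We have $t_j^\gamma=N_j^\gamma\lambda_j^{-2\beta}$, so Gr\"onwall's inequality yields
\begin{equation}\label{e:close}
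\|(v-u_j)(t_j)\|_{L^2}^2\lesssim\ee^{Cj^2}\big(\lambda_{j+1}^{-2\beta}+h(t_j)\big)=o(\lambda_j^{-2\beta}).
\end{equation}

Consider the third component of $u_j(t_j)$. Its Fourier coefficient in $x_1$ at frequency $\lambda_j$ is $(2\ii)^{-1}\lambda_j^{-\beta}\ee^{-\ii\phi(x_2)}$, where $\phi=\lambda_jt_jf_j$. For $y=(N_j\lambda_j)^{-1}$ we have, uniformly in $x_2$,
\[ \phi(x_2+y)-\phi(x_2)=\cos(\lambda_jx_2)+o(1). \]
Therefore the increment of $u_j(t_j)$ by the vector $(0,y,0)$ has $L^2$ norm at least a constant times $\lambda_j^{-\beta}$. By \eqref{e:close}, the same is true for $v(t_j)$. Hence
\[ [v(t_j)]_\beta\gtrsim(\lambda_jy)^{-\beta}=N_j^\beta\longrightarrow\infty. \]
This proves Theorem \ref{t:sharp}. \qed

\appendix
\section{Multipliers and inverse divergence operators}\label{s:mult}
By a homogeneous multiplier we mean one whose symbol is smooth away from the origin. The following standard estimates come from convolution kernels on $\R^3$, so they do not depend on the period $L$.

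If $T$ has degree $-j$ with $j\in\{0,1\}$, then for any $\alpha\in(0,1)$,
\begin{equation}\label{e:high}
\|T(1-S)f\|_{k+j+\alpha}\lesssim\|f\|_{k+\alpha}.
\end{equation}
For $j=0$, $T(1-S)$ is a Calder\'on--Zygmund operator whose kernel decays rapidly at infinity. If $T$ has degree $1$, the kernel $\mathcal K$ of $TS$ has zero integral and satisfies
\begin{equation}\label{e:ker}
|\nabla^k\mathcal K(x)|\lesssim(1+|x|)^{-4}.
\end{equation}
By scaling, this gives
\begin{equation}\label{e:low}
\|\PP\div S_\lambda G\|_0\lesssim\lambda^{1-\beta}[G]_\beta.
\end{equation}

For a vector field $F$, the matrix $\mathcal DF=\nabla F+\nabla F^{\mathsf T}-(\div F)\Id$ is symmetric, and $\div\mathcal DF=\Delta F$. We set $\mathcal R=\mathcal D\Delta^{-1}$. Let $k_r$ be the Newtonian potential for which $\Delta k_r$ is the Dirac mass minus $\psi_r$. Since $\psi$ is radial, $k_r$ is supported in $\bar B_r$. Its gradient has zero integral and $L^1$ norm $O(r)$. Hence $Y_rf=\mathcal D(k_r*f)$ satisfies \eqref{e:Y}.

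\begin{lem}\label{l:poisson}
Let $\Pi=\Pi_s(\cdot-y)$, and let $|\cdot|_p$ be the norm in $L^p(\Pi\dd x)$. If $w$, $p$ and $G$ are periodic, $\div w=0$ and $-\Delta p=\div\div G$, then
\[ \Big|\int\Pi\,w\cdot\nabla p\dd x\Big|\lesssim s^{-1}|G|_{3/2}\,|w|_3. \]
\end{lem}
\begin{proof}
By scaling we may take $s=1$. Convolution with $\Pi_1$ is bounded in $|\cdot|_{3/2}$, by Jensen's inequality and $\Pi_1*\Pi_1=\Pi_2\le2\Pi_1$. By \eqref{e:ker}, $|\nabla Sp|\lesssim\Pi_1*|G|$, which settles the contribution of $Sp$.

For $(1-S)p$, integrate by parts and use $|\nabla\Pi|\lesssim\Pi$. It remains to show that $|(1-S)p|_{3/2}\lesssim|G|_{3/2}$. Outside the unit ball, the kernel of this operator is bounded by $C\Pi_1$. The part inside the unit ball is handled by the Calder\'on--Zygmund inequality, since $\Pi$ varies by a bounded factor on unit balls.
\end{proof}

\section{The linearised equation}
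\begin{lem}\label{l:lin}
Let $0<\theta,\alpha<1$. Let $v$ be divergence-free on $\T_L$, with $[v]_\theta\lesssim1$ and $\|\nabla v\|_k\lesssim1$ for all $k$. There is a linear operator $B_v$ on symmetric matrix fields, acting at each fixed time, such that $u=\PP\div Z$ satisfies
\[ \partial_tu+\PP\div(v\otimes u+u\otimes v)=\PP\div\big(\partial_tZ+v\cdot\nabla Z+B_vZ\big). \]
Uniformly in $L$, we have $\|B_vZ\|_k\lesssim\|Z\|_{k+\alpha}$ and $\|u\|_k\lesssim\|Z\|_{k+1+\alpha}$.
\end{lem}
\begin{proof}
We need a bounded symmetric field $B_vZ$ that has the same divergence, up to a gradient, as
\[ \Gamma(v,Z)=v\otimes u+u\otimes v-v\cdot\nabla Z. \]
For $\lambda\in2^{\mathbb Z}$, let $Z_\lambda=(S_\lambda-S_{\lambda/2})Z$. Write $u_\lambda=\PP\div Z_\lambda=\div Z_\lambda-\nabla\phi_\lambda$. The fields $\nabla Z_\lambda$, $u_\lambda$ and $\nabla\phi_\lambda$ are all $O(\lambda\|Z_\lambda\|_0)$, and each further derivative costs a factor $\lambda$. Summing in $\lambda$ gives the bound on $u$.

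Split $v=v^\flat+v^\sharp$ with $v^\flat=S_{\lambda/8}v$. Then
\[ \|\nabla v^\flat\|_0+\lambda\|v^\sharp\|_0\lesssim m_\lambda:=\min(1,\lambda^{1-\theta}), \]
and all derivatives of $v^\sharp$ of positive order are $O(1)$. Consequently
\begin{equation}\label{e:piece}
\|\Gamma(v^\sharp,Z_\lambda)\|_k\lesssim m_\lambda\max(1,\lambda^k)\|Z_\lambda\|_0.
\end{equation}
A direct computation gives $\div\Gamma(v^\flat,Z_\lambda)=F_\lambda-\nabla(v^\flat\cdot\nabla\phi_\lambda)$, where
\[ (F_\lambda)_i=u_\lambda\cdot\nabla v^\flat_i-\partial_jv^\flat_l\,\partial_l(Z_\lambda)_{ij}+\partial_iv^\flat_l\,\partial_l\phi_\lambda. \]
This field has size $O(m_\lambda\lambda\|Z_\lambda\|_0)$, and its spectrum lies in $\lambda/4\le|\xi|\le3\lambda$. So $\mathcal RF_\lambda$ also obeys the bound \eqref{e:piece}. We define
\[ B_vZ=\sum_\lambda\big(\Gamma(v^\sharp,Z_\lambda)+\mathcal RF_\lambda\big). \]
Since $\|Z_\lambda\|_0\lesssim\min(1,\lambda^{-k-\alpha})\|Z\|_{k+\alpha}$, the series converges in $C^k$ with the stated bound. The mean of $Z$ does not contribute to $\Gamma$, so the identity follows.
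\end{proof}

\end{document}
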